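\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\bG}{\mathbf G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rb}{\overline\rho}
\newcommand{\rt}{\widetilde\rho}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
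\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Fermat's Last Theorem over $\Q(i)$]{Fermat's Last Theorem over $\Q(i)$ and two other quadratic imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fermat's Last Theorem over $\Q(i)$. We also show that $a^p+b^p+c^p=0$ has no non-trivial solution over $\Q(\sqrt{-2})$ or $\Q(\sqrt{-7})$ for any prime $p\ge5$. These statements were known under Serre's modularity conjecture for the field in question. We replace that conjecture by a duality argument on the Shimura variety of $\mathrm U(2,2)$.
\end{abstract}

\maketitle

\section{Introduction}

The modular approach to Fermat's equation needs two ingredients: modularity of the Frey curve, and level lowering for its mod $p$ representation $\rb$. Both are available over real quadratic fields, where they were used by Jarvis and Meekin \cite{JM} and by Freitas and Siksek \cite{FS}.

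Over quadratic imaginary fields the first ingredient has recently been supplied. Caraiani and Newton \cite{CN} proved modularity over infinitely many such fields, among them $\Q(i)$ and $\Q(\sqrt{-2})$, and \cite{OAI} proves it over all of them. The second ingredient is harder, because the classes it should produce may be torsion. The introduction of \cite{CN} names it as the obstacle to applications to Fermat's equation. Accordingly, the asymptotic results of \c Seng\"un and Siksek \cite{SS} assume Serre's modularity conjecture, together with a second conjecture. Under Serre's conjecture alone, \c Turca\c s \cite{T1} proved Theorem \ref{main} below, and in \cite{T2} he treated solutions with $2\mid abc$ over the other fields of class number one.

We remove the hypothesis from the theorem of \cite{T1}. There are four difficulties.
\begin{enumerate}
\item A representation of $G_K$ need not have a minimally ramified lift to characteristic zero. The symplectic representation $\overline r=\Ind_K^\Q\rb$ does have one. Once it is known to be automorphic, it gives a cusp form on $\mathrm U(2,2)$ of small level with residual representation $\rb\oplus\rb^c$.
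\item Automorphy of that lift requires an ordinary automorphic lift of $\overline r$, whereas the Frey curve may be supersingular at $p$. We construct one using the cyclic covers and the prime switch of \cite{OAI}, followed by transfer to $\GSp_4$ as in \cite{HST,Mok14}.
\item We must pass from the cusp form to the Bianchi manifolds in the boundary. We place the form in a patched family which meets the reducible locus at a point $x$. If the boundary contributes nothing at $x$, then the middle cohomology is self-dual there. Together with the outer automorphism of $\mathrm U(2,2)$, this forces the ideal of reducibility into the square of the maximal ideal. A Selmer group computation shows that it is generated by a regular parameter. This is the main new step.
\item The boundary does not have weight $2$. We choose the lift at $p$ so that a congruence between Hecke operators reduces us to weight $2$. The level is then small enough for a computation by hand.
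\end{enumerate}
The use of the boundary comes from Scholze \cite{Sch15} and \cite{ACC}, and the study of lattices near a reducible point from Ribet \cite{Rib} and Bella\"iche and Chenevier \cite{BC}. Patching with ultrafilters is due to Scholze \cite{Sch18}, and Sweeting \cite{Sw} applied it to Galois cohomology. Manning \cite{Man} exploited the self-duality of patched modules.

Throughout, $K\in\{\Q(i),\Q(\sqrt{-2}),\Q(\sqrt{-7})\}$.

\begin{theorem}\label{main}
For every prime $p\ge5$, the equation
\begin{equation}\label{fermat}
a^p+b^p+c^p=0
\end{equation}
has no solution with $a,b,c\in K\setminus\{0\}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge3$. The equation $a^n+b^n=c^n$ has a solution in $K\setminus\{0\}$ if and only if $(K,n)$ is $(\Q(\sqrt{-2}),3)$ or $(\Q(\sqrt{-7}),4)$. In particular, Fermat's Last Theorem holds over $\Q(i)$.
\end{corollary}

Our argument covers $p\ge11$. For $p=5,7$, Gross and Rohrlich \cite[Theorem 5.1]{GR} showed that the non-trivial quadratic points of \eqref{fermat} are defined over $\Q(\sqrt{-3})$.

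To deduce the corollary, note that the Fermat cubic has only trivial points over $\Q(i)$ and $\Q(\sqrt{-7})$ \cite[\S1]{T1}. Aigner \cite{Ai} excluded $n=6,9$ over all quadratic fields, and $n=4$ over all but $\Q(\sqrt{-7})$. There the non-trivial points of $X^4+Y^4=1$ have coordinates $\pm(1\pm\sqrt{-7})/2$ \cite{Mor}. These are not squares, which excludes $n=8$. The two exceptions are witnessed by $(2+\sqrt{-2})^3+(2-\sqrt{-2})^3=(-2)^3$ and $(1+\sqrt{-7})^4+(1-\sqrt{-7})^4=2^4$.

We do not prove Serre's conjecture, and we make no claim about other fields. We use the endoscopic classification of Arthur and Mok \cite{Art,Mok15}, whose outstanding inputs are supplied by the preprints \cite{AGIKMS,HD}. The other preprints on which the proof depends are \cite{CN,Kos,OAI}.

\section{Mod $p$ eigenforms for $\GL_2$ over $K$}

Fix a prime $p\ge11$. Let $L/\Q_p$ be a finite extension, enlarged when necessary, with integers $\OO$, uniformizer $\varpi$, residue field $\F$ and valuation $\val(p)=1$. The cyclotomic character $\eps$ has Hodge--Tate weight $1$, and a superscript $c$ denotes conjugation. Let $\fn$ be the product of the primes of $K$ above $2$. Each of these has residue field $\F_2$.

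\begin{lemma}\label{manin}
Let $\Gamma\subset\SL_2(\OO_K)$ consist of the matrices that are upper triangular modulo $\fn$, and let $Y=\Gamma\backslash\mathcal H_3$. The maps $H^i_c(Y,\F)\to H^i(Y,\F)$ are zero.
\end{lemma}

\begin{proof}
By Poincar\'e duality it suffices to treat $i=1$. The group $H^1_c$ consists of the $\Gamma$-invariant homomorphisms $\Phi$ from degree zero divisors on $\mathbb P^1(K)$ to $\F$. The kernel of $H^1_c\to H^1$ has dimension one less than the number of cusps. There are at least $2$ cusps, and at least $4$ for $\Q(\sqrt{-7})$, distinguished by the greatest common divisor of the denominator with $\fn$.

As $\OO_K$ is Euclidean, $\Phi$ is determined by the function $g\mapsto\Phi(g0-g\infty)$ on $\Gamma\backslash\SL_2(\OO_K)=\mathbb P^1(\OO_K/\fn)$. This function is killed by $1+s$ and $1+u+u^2$, where $s,u$ are the usual generators of $\mathrm{PSL}_2(\Z)$. They act through $S_3$. On $\mathbb P^1(\F_2)$ these relations leave a space of dimension $1$. The set $\mathbb P^1(\F_2)^2$ is the union of such an orbit and a free orbit, on which they leave dimension $6-3-2+1=2$. So $\dim H^1_c\le1$, respectively $\le3$.
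\end{proof}

Let $Q$ be a finite set of primes of norm $\equiv1\pmod p$. Let $\cU\subset\GL_2(\widehat\OO_K)$ be of Iwahori type at $\fn$ and $Q$, and maximal elsewhere. Let $\xi:\cU\to(\OO/p)^\times$ be the product of characters of $p$-power order at $Q$ and a quadratic character of the determinant away from $p$. We write $H^*(\cU,-)$ for the cohomology of the Bianchi orbifold of level $\cU$.

Consider a maximal ideal $\fm$ of the algebra generated by the unramified Hecke operators and the Bernstein centres at $Q$. We call it \emph{good} if the Galois representation attached to it in \cite{Sch15} is absolutely irreducible, and if at each prime of $Q$ it corresponds to two distinct unramified characters.

Put $\nu=(p-1)/2$ if $p$ splits in $K$. If $p$ is inert, let $\nu$ be a positive multiple of $p^2-1$. Given an embedding $K\to L$ inducing $\fp$, let $V_\nu$ be $\mathrm{Sym}^{2\nu}\OO^2\otimes\det^{-\nu}$ through that embedding. At $\fp$ we have the Hecke operators $T=p^\nu[\diag(p,1)]$ and $Z=[\diag(p,p)]$.

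\begin{lemma}\label{slope}
If $\fm$ is good, then $H^*(\cU,V_\nu/p\otimes\xi)_\fm$ is killed by $T^2-Z$ when $p$ splits, and by $T(T^2-Z)$ when $p$ is inert.
\end{lemma}

\begin{proof}
Let $\chi=\det^\nu\bmod p$, a character of $\GL_2(\OO_\fp)$. We claim that $H^*(\cU,\chi\xi)_\fm=0$. By d\'evissage we may reduce the coefficients modulo $\varpi$. As the characters at $Q$ are distinct, we may then remove $Q$ from the level \cite[Lemma 6.5.8]{ACC}. As $\fm$ is not Eisenstein, what remains is interior cohomology. The coefficients become trivial on the cover $Y$, whose degree is prime to $p$, so Lemma \ref{manin} proves the claim.

Let $\cU'\subset\cU$ be of Iwahori type at $\fp$. On $H^*(\cU',\chi\xi)_\fm$ the trace to level $\cU$ is zero. Hence $U_\fp$ is minus the Atkin--Lehner operator, and $U_\fp^2=Z$.

Modulo $p$, the element $p^\nu\diag(p,1)$ acts on $V_\nu$ as the projection to an extreme weight line, and the Iwahori subgroup acts on this line by $\chi$. As in \cite{AS}, this gives maps
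\[
H^*(\cU,V_\nu/p\otimes\xi)\xrightarrow{\ A\ }H^*(\cU',\chi\xi)\xrightarrow{\ B\ }H^*(\cU,V_\nu/p\otimes\xi)
\]
with $BA=T$ and $AB=U_\fp$. Thus $T(T^2-Z)=B(U_\fp^2-Z)A=0$ after localisation. If $p$ splits, then $V_\nu/p$ is the Steinberg summand of the representation induced from $\chi$. So $A$ is injective, and $A(T^2-Z)=(U_\fp^2-Z)A=0$.
\end{proof}

\section{The Fermat equation and a twist of the Frey curve}

Suppose from now on that \eqref{fermat} has a non-trivial solution. We take $a,b,c\in\OO_K$ coprime and put
\[
E_0:\ Y^2=X(X-a^p)(X+b^p).
\]
At odd primes $E_0$ is semistable, and $E_0[p]$ is unramified outside $2p$ and finite flat above $p$ \cite[Lemma 3.1]{T1}. A prime $\mathfrak a\mid2$ divides exactly one of $a,b,c$. Hence
\[
v_{\mathfrak a}(j(E_0))=8v_{\mathfrak a}(2)-2p\,v_{\mathfrak a}(abc)
\]
is negative and prime to $p$. If $p$ splits we write $p\OO_K=\fp_0\fp_1$, and otherwise we put $\fp_1=p\OO_K$.

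\begin{lemma}\label{twist}
There are a quadratic twist $E$ of $E_0$ and a split prime $\ell=\mathfrak l\mathfrak l^c\nmid14p$, which is a primitive root modulo $p$, such that $\rb=E[p]$ has the following properties.
\begin{enumerate}
\item Above $2$, $E$ has split multiplicative reduction and $\rb$ is ramified.
\item $\rb$ is unramified outside $2p\mathfrak l$, and inertia at $\mathfrak l$ has image $\{\pm1\}$.
\item At $\fp_0$, $E$ is semistable and $\rb$ is finite flat. The same holds at $\fp_1$ after twisting by the character $\overline\eps^{\,\nu}$, which has order at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Twist by $\delta\lambda$. Here $\delta$ is a product of generators of primes above $2$, multiplied by a generator of $\fp_1$ if $p$ splits, and $\lambda$ generates a prime $\mathfrak l\nmid14abc$ of degree one. By Dirichlet's theorem we can prescribe $\lambda$ modulo $2^jp$ for any $j$. This allows us to prescribe the twist above $2$ and the norm $\ell$ modulo $p$.
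\end{proof}

The curve $E$ has no complex multiplication. It is modular by \cite[Theorem 1.1]{OAI}, and for the first two fields already by \cite[Theorem 1.1]{CN}. Let $\Sigma$ be the set of primes dividing $2p\ell\operatorname{disc}K$. The representation $\overline r=\Ind_K^\Q\rb$ is symplectic with multiplier $\overline\eps$, and $\overline r|_{G_K}=\rb\oplus\rb^c$. A generator $\gamma$ of tame inertia at $\mathfrak l$ acts on this sum as $(-1,1)$. In particular $\rb\not\cong\rb^c$.

\section{Local computations and the image of $\rb$}

The first lemma slightly sharpens \cite[\S4]{T1}, by the same method.

\begin{lemma}
The representation $\rb:G_K\to\GL_2(\F_p)$ is surjective.
\end{lemma}

\begin{proof}
The image contains a transvection and the determinant is surjective, so it suffices to show that $E_0[p]$ is irreducible. Otherwise let $\psi,\psi'$ be its characters. Their squares are unramified outside $p$, and at each prime above $p$ one of $\psi,\psi'$ is unramified.

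If one of them is unramified at all primes above $p$, then its square is trivial. A twist of a curve isogenous to $E_0$ then has a subgroup $\Z/2\times\Z/2p$ over $K$, contrary to \cite{Kam,KM}. So $p$ splits, and $\psi^2$ agrees with $\overline\eps^2$ on inertia at one prime $\fp\mid p$ and is unramified elsewhere. Let $\pi$ be $1+i$, $\sqrt{-2}$ or $(1+\sqrt{-7})/2$. Class field theory gives $\psi^2(\Frob_\pi)\equiv\pi^2\pmod\fp$, and the Tate curve shows that this value is $1$ or $4=\pi^2\overline\pi^2$. Thus $p$ divides the norm of $\pi^2-1$, which is $5$, $9$ or $8$.
\end{proof}

\begin{lemma}\label{elements}
The restriction of $\overline r$ to $G_{\Q(\zeta_p)}$ is absolutely irreducible. There are $\sigma_0\in G_{K(\zeta_p)}$ and $z\in G_K$ such that $\overline r(\sigma_0)$ has four distinct eigenvalues in $\F_p$, $\overline r(z)$ is scalar, and $\overline\eps(z)\ne1$.
\end{lemma}

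\begin{proof}
The image $H\subset\SL_2(\F_p)^2$ of $G_{K(\zeta_p)}$ surjects onto both factors and contains $(\pm1,\pm1)$. As $K\not\subset\Q(\zeta_p)$, the first claim follows. By Goursat's lemma, $H$ is either everything or the preimage of the graph of an automorphism of $\mathrm{PSL}_2(\F_p)$. Let $\beta$ generate $\F_p^\times$. In both cases $H$ contains a pair with eigenvalues $\beta^{\pm1}$ and $-\beta^{\pm1}$, which gives $\sigma_0$. Choose $z$ with $\rb(z)=\beta$. In the second case $\rb^c(z)=\pm\beta$. So in both cases we can multiply $z$ by an element of $H$ to get $\overline r(z)=\beta$.
\end{proof}

The \emph{Frobenius eigenvalues} of a crystalline representation $\rho$ are those of the linearised Frobenius on $D_{\rm cris}(\rho^\vee)$. We use potential diagonalisability in the sense of \cite[\S1.4]{BLGGT}. It holds for crystalline representations that are triangular over a finite extension or lie in the Fontaine--Laffaille range, and it is constant on components of crystalline lifting rings. Let $\tau_0,\tau_1:K\to L$ be the two embeddings, with $\tau_1$ inducing $\fp_1$.

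\begin{proposition}\label{local}
For a suitable $\nu$ as in Section 2, there are crystalline, potentially diagonalisable lifts $\rho_\fp$ of $\rb|_{G_{K_\fp}}$, for $\fp\mid p$, with determinant $\eps$ and Hodge--Tate weights $\{0,1\}$ at $\tau_0$ and $\{-\nu,\nu+1\}$ at $\tau_1$. The Frobenius eigenvalues at $\fp_1$ are $p^{-\nu}\alpha$ and $p^\nu N\fp_1/\alpha$, the first having valuation at most that of the second, and
\[
\val(\alpha^2-1)<1\ \text{ if $p$ splits},\qquad \val(\alpha(\alpha^2-1))<1\ \text{ if $p$ is inert}.
\]
\end{proposition}

\begin{proof}
At $\fp_0$ take any Fontaine--Laffaille lift with determinant $\eps$. Let $\chi$ be the Lubin--Tate character of $K_{\fp_1}$ for the uniformizer $p$, composed with $\tau_1$. Then $\chi^{2\nu}\equiv1\pmod p$.

(i) Suppose the semistable curve in Lemma \ref{twist}(3) is ordinary or multiplicative at $\fp_1$. Then $\rb$ is locally an extension of $\overline\chi^{-\nu}\overline\mu$ by $\overline\eps\,\overline\chi^\nu\overline\mu^{-1}$, with $\overline\mu$ unramified. Choose an unramified lift $\mu$ for which $\alpha=\mu(\Frob)$ satisfies $\val(\alpha^2-1)<1$, and put $\psi=\chi^{2\nu}\mu^{-2}$. If $\overline\psi\ne1$, then $H^2(\OO(\eps\psi))=0$ and the extension lifts. Otherwise the obstruction is the cup product of the extension class with the leading term of $\psi-1$. That term is unramified and the class is peu ramifi\'ee, so the obstruction vanishes. The lift is crystalline because $H^1_f=H^1$ for $\eps\psi$.

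(ii) Suppose the curve is supersingular and $p$ splits. Take the twist by $\eps^{-\nu}$ of the representation induced from a crystalline character of $\Q_{p^2}$ with weights $(0,p)$, normalised to have determinant $\eps$. Here $\val(\alpha)>0$.

(iii) Suppose the curve is supersingular and $p$ is inert. Locally $\rb$ is a sum of two characters. For a suitable unit $\mu$ with $\mu^2\ne1$ and any $a_0,a_1$ of positive valuation, $\rb^\vee$ is the reduction of the Fontaine--Laffaille module with bases $e_i,f_i$ at $\tau_i$, filtration spanned by the $f_i$, and
\[
\varphi e_0=a_0e_1+f_1,\quad \varphi f_0=-pe_1,\quad \varphi e_1=a_1e_0+\mu f_0,\quad \varphi f_1=-p\mu^{-1}e_0 .
\]
Here $\varphi^2$ has determinant $p^2$ and trace $a_0a_1-p\mu-p\mu^{-1}$. Fix $a_1$ of valuation $1/4$, and put $a_0=(\alpha+p^2/\alpha+p\mu+p\mu^{-1})/a_1$. Let $\alpha$ range over the connected affinoid $\mathcal Y$ obtained from $\{1/2\le\val\alpha\le1\}$ by removing a small open disc around $-p\mu^{-1}$. It contains $\alpha_1=-p\mu$, where $a_0=0$.

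On $\mathcal Y$ the $\alpha$-eigenline of $\varphi^2$ is transverse to the filtration at both embeddings. Let $\delta_w$ be the product of the unramified character $p\mapsto\alpha$ and $\langle\chi\rangle^w$, where $\langle\chi\rangle$ is the pro-$p$ part of $\chi$ and $w$ lies in a small disc $\mathcal B$. Put $\delta_w'=\eps^{-1}\delta_w^{-1}$. The $(\varphi,\Gamma)$-module of our family is then an extension of $\cR(\delta_0')$ by $\cR(\delta_0)$.

Put $\eta_w=\delta_w/\delta_w'$. By the computation of the cohomology of rank one modules in \cite[\S6.2]{KPX}, $H^0$ and $H^2$ vanish for $\eta_w$ on $\mathcal Y\times\mathcal B$, and for $\tau_0^{-1}\eta_w$ on $\{\alpha_1\}\times\mathcal B$. So the groups $H^1$ form vector bundles of rank $2$ and commute with base change. The weight of $\tau_0^{-1}\eta_w$ at $\tau_0$ is zero. Hence over $\{\alpha_1\}\times\mathcal B$ the kernel of $H^1(\eta_w)\to H^1(\tau_0^{-1}\eta_w)$ is a line subbundle.

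A class lies in this kernel exactly when the inclusion $\cR(\tau_0\delta'_w)\subset\cR(\delta'_w)$ lifts to the extension. This is so at $(\alpha_1,0)$, where $e_0,f_1$ span a subobject. We may therefore extend our class from $\mathcal Y\times\{0\}$ to $\mathcal Y\times\mathcal B$ so that it stays in the kernel along $\{\alpha_1\}\times\mathcal B$.

The locus where a family of $(\varphi,\Gamma)$-modules comes from a family of Galois representations is open in the adic topology and commutes with base change \cite[Theorem 1.2]{Hel}. By quasi-compactness it contains $\mathcal Y\times\mathcal B$ after shrinking $\mathcal B$. The residual semisimplification is constant on this connected space.

Take a positive multiple $\nu\in\mathcal B$ of $p^2-1$. Over $\mathcal Y\times\{\nu\}$ the duals of these representations are crystalline, since $H^1_f=H^1$ for $\eta_\nu$. They have the required weights and eigenvalues. At $\alpha_1$ the representation is reducible, as $\cR(\tau_0\delta_\nu')$ is \'etale. Locally on $\mathcal Y$, the choice of a lattice and of an open subgroup acting trivially on its reduction maps the family to the smooth generic fibre of a crystalline lifting ring. As $\mathcal Y$ is connected, every member is potentially diagonalisable. Take one with $\val\alpha=1/2$, and a lattice in it with semisimple reduction.
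\end{proof}

We also fix lifts $\rho_w$ with determinant $\eps$ at the other places $w$ above $\Sigma$. Above $2$ we take the Tate module of $E$. Elsewhere we take lifts on which inertia acts through its residual image, with algebraically independent traces of Frobenius. For these places, $\ad\rho_w(1)$ and $\Hom(\rho^c_w,\rho_w)(1)$ have no invariants over any finite extension. Here $\rho_w^c$ is the conjugate of the lift at $w^c$.

\section{Automorphy of the induced representation}

We use the following case of \cite[Theorem 8.1]{AKT}. Let $F$ be a CM field, Galois over $\Q$, and let $q\ge7$ be prime. Let $\varrho$ be a two-dimensional $q$-adic representation of $G_F$ with cyclotomic determinant, unramified almost everywhere and potentially ordinary with weights $\{0,1\}$ above $q$. Suppose that its residual image contains $\SL_2(\F_q)$, and that it is congruent to an ordinary cuspidal representation of $\mathrm{PGL}_2$ of weight $2$. Then $\varrho$ is automorphic. The genericity hypothesis of that theorem follows from \cite[Lemma 2.3]{AN}.

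\begin{lemma}\label{switch}
There is a solvable Galois totally real field $F^+$, with $\overline r|_{G_{F^+(\zeta_p)}}$ absolutely irreducible, such that over $F=KF^+$ the representation $\rb$ arises from a cuspidal representation $\pi$ of $\mathrm{PGL}_2$ of weight $2$ which is a twist of Steinberg at every place above $p$.
\end{lemma}

\begin{proof}
Choose a prime $p'\notin\Sigma$, $p'\ge11$, such that $E[p']$ has full image and $E$ is good ordinary above $p'$. Put $m=pp'$ and $F^+=F_1\Q(\zeta_m)^+$. Here $F_1$ is solvable, Galois, totally real and disjoint from $K(E[m],E^c[m])$, and $E[m]$ is rational over $F_w$ for all $w\mid m$ \cite[Lemma 4.1.2]{CHT}. The proof of Lemma \ref{elements} gives irreducibility over $F^+(\zeta_p)$.

We use the curves of \cite[\S3]{OAI}, which have antecedents in \cite{Ell}. Write $E:y^2=h(x)$. On $E_t:h(t)y^2=h(x)$ let $R=(t,1)$. Let $f$ be the function with divisor $(mR)-(-mR)-m(R)+m(-R)$ and $f(O)=1$. The curve $C_t:Y^m=f$ has genus $m$ and an involution $(P,Y)\mapsto(-P,1/Y)$. Let $J_t$ be the Jacobian of the quotient, so that $\operatorname{Jac}C_t$ is geometrically isogenous to $E_t\times J_t^2$.

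The operators $[\zeta]+[\zeta^{-1}]$, for $\zeta\in\mu_m$, give $J_t$ real multiplication over $F$. So each character $\chi\neq1$ of $\mu_m$ gives a two-dimensional compatible system $\varrho_\chi$ of $G_F$ with cyclotomic determinant. On $G_{F(\zeta_m)}$ it is the $\chi$-part of the Tate module of $C_t$. Let $\varrho_1$ be the system of $E_t$.

Regard $R$ as a moving point of $E$. When $\pm mR$ collide, one blow-up separates them, and the cover of the exceptional line is rational. Two cases are needed, both proved in \cite[\S3]{OAI}.
\begin{itemize}
\item At $R=O$ the cover of $E$ becomes trivial. The Jacobian has good reduction $E^m$, and $\mu_m$ permutes the factors regularly.
\item At a point $R_*$ of exact order $2m$ the cover of $E$ becomes connected and \'etale. It meets the rational component in $m$ nodes.
\end{itemize}

By the first case, the Tate modules of $C_t$ are free of rank $2$ over the group ring of $\mu_m$. So congruent characters give congruent representations of $G_{F(\zeta_m)}$. The decomposition group at $R=O$ shows that the generic residual image of each $\varrho_\chi$ at $q\in\{p,p'\}$ contains $\SL_2(\F_q)$. By Hilbert irreducibility with weak approximation, choose $t\in F$ preserving these images and close to $x(R_*)$ at each $w\mid m$. The congruences then hold over $F$ up to quadratic twist.

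Stable reduction is locally constant on $\overline{\mathcal M}_m(\overline F_w)$. By the second case, $J_t$ therefore has potentially toric reduction at each $w\mid m$. For $\chi\ne1$ it follows that $\varrho_\chi$ is potentially ordinary above $m$. If it is automorphic, then the automorphic representation is a twist of Steinberg above $m$, and so is ordinary. This follows from genericity and local-global compatibility up to semisimplification \cite{Var}, applied at the other prime.

Let $\chi,\chi'$ have orders $p,p'$. Up to quadratic twists we have
\[
\varrho_1\equiv\varrho_{\chi'}\ (p'),\qquad \varrho_{\chi'}\equiv\varrho_{\chi\chi'}\ (p),\qquad \varrho_{\chi\chi'}\equiv\varrho_\chi\ (p'),\qquad \varrho_\chi\equiv\varrho_1\ (p).
\]
The system $\varrho_1$ is automorphic by solvable base change, and ordinary above $p'$. Three applications of the lifting theorem show that $\varrho_\chi$ is automorphic. A quadratic twist of it gives $\pi$.
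\end{proof}

\begin{proposition}\label{ordinary}
After enlarging $F^+$, keeping the properties in Lemma \ref{switch}, $\overline r|_{G_{F^+}}$ is ordinarily automorphic in the sense of \cite{BLGGT}.
\end{proposition}

\begin{proof}
We may assume that every $v\mid p$ of $F^+$ splits in $F$, and that $\pi$ is Steinberg above $p$. Its automorphic induction to $F^+$ is cuspidal and of symplectic type. By \cite[Theorem 1.5.2]{Art}, every member of the corresponding packet for $\mathrm{PGSp}_4$ is automorphic (compare \cite{Mok14}). Take the holomorphic limit of discrete series at infinity, and type VIa of \cite{RS} above $p$. We obtain a Hilbert--Siegel cusp form $f$ of parallel weight $2$ and Iwahori level above $p$.

In weight $k$, let $U_{v,1}$ and $U_{v,2}$ be $q_v^{k-3}$ times the Iwahori double cosets of $\diag(\varpi_v,\varpi_v,1,1)$ and $\diag(\varpi_v^2,\varpi_v,\varpi_v,1)$. They act on Fourier coefficients by sums of substitutions of the index which do not depend on $k$. On an exponent with ordered Satake parameters $(s_1,s_2,s_2^{-1},s_1^{-1})$, their eigenvalues are $q_v^{k-3/2}s_1$ and $q_v^{k-1}s_1s_2$. Type VIa has the exponent $s_1=s_2=q_v^{-1/2}$. So we may take $U_{v,i}f=f$.

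Let $h$ lift a power of the Hasse invariant \cite[\S2.6]{MT}. After replacing it by a product of translates, it has trivial central character and weight divisible by $2(p-1)$, and its Fourier expansions are congruent to $1$. Then $fh$ is a Hecke eigenvector modulo $\varpi$ in the lattice of forms with integral expansions.

The Deligne--Serre lemma gives a congruent eigenform of weight $k>3$ on which all $U_{v,i}$ have unit eigenvalues. Its Galois representation is residually irreducible, so it transfers to a regular algebraic self-dual cuspidal representation of $\GL_4$. At $v\mid p$, the Satake parameters have valuations $\pm(k-\frac32)\val q_v$ and $\pm\frac12\val q_v$. This is the condition of being ordinary.
\end{proof}

\section{Deformations with auxiliary primes}

Fix a non-principal ultrafilter $\mathcal F$ on $\mathbb N$. An \emph{auxiliary prime} is a sequence $q=(q_N)$ of primes outside $\Sigma$, split in $K$, such that $\overline r(\Frob_{q_N})$ is conjugate to $\overline r(\sigma_0)$ and $q_N\to1$ in $\Z_p$ along $\mathcal F$.

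Let $Q$ be a finite set of auxiliary primes, distinct at each $N$. Let $\cG_N$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of the splitting field of $\overline r$ unramified outside $\Sigma\cup Q_N$. These groups have a bounded number of generators. If $\cG_N(j)$ is the intersection of the open normal subgroups of index at most $j$, then
\[
\cG=\varprojlim_j\ \prod\nolimits_{\mathcal F}\cG_N/\cG_N(j)
\]
is a finitely generated profinite group. Its representations on finite modules are germs of representations of the $\cG_N$. It has a subgroup $\cG_K$ of index $2$, and decomposition groups $G_v$ at $\Sigma$ and $Q$. We lift $\sigma_0$ and $z$ to elements of $\cG$ of order prime to $p$. Then $\eps(\sigma_0)=1$.

For a finite module $M$ put $H^i(M)=\prod_{\mathcal F}H^i(G_{\Q,\Sigma\cup Q_N},M)$. Define local cohomology, and cohomology $H^i_\Sigma(M)$ with compact support at $\Sigma$, in the same way. These groups are finite, and $H^1(M)=H^1(\cG,M)$. We pass to lattices by inverse limits and then to $L$-vector spaces. Poitou--Tate duality and the Greenberg--Wiles formula survive these exact operations. In particular
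\[
\Ob(M)=\ker\Bigl(H^2_\Sigma(M)\to\bigoplus_{q\in Q}H^2(G_q,M)\Bigr)
\]
is dual to the group of classes in $H^1(M^*(1))$ that are trivial at $Q$. We write $H^1_f$ for the classes that are crystalline above $p$, with no other condition.

\begin{lemma}\label{TW}
Let $M$ be a representation of $\cG$ over $\F$ or $L$ on which $z$ acts trivially. Suppose that every non-zero $\cG_K$-submodule of $M^*$ has a non-zero $\sigma_0$-fixed vector. Then $\Ob(M)=0$ after enlarging $Q$.
\end{lemma}

\begin{proof}
The dual group has finite dimension and can only shrink as $Q$ grows. Let $\phi$ be a non-zero class in it, and let $\cG_1$ be the kernel of $M$, $\eps$ and $\overline r$. The element $z$ is central in $\cG/\cG_1$ and acts on $M^*(1)$ by a scalar other than $1$. Hence $\phi(\cG_1)$ spans a non-zero submodule. As $\sigma_0$ is semisimple, this submodule is not contained in $(\sigma_0-1)M^*$. So $\phi(\sigma)\notin(\sigma_0-1)M^*$ for some $\sigma\in\cG_1\sigma_0$. By Chebotarev's theorem $\sigma$ is the Frobenius of an auxiliary prime, and adding that prime to $Q$ removes $\phi$.
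\end{proof}

\begin{proposition}\label{point}
There are a set $Q$ of $g$ auxiliary primes and a lift $\rho:\cG_K\to\GL_2(\OO)$ of $\rb$, with determinant $\eps$ and the local restrictions chosen in Section 4, such that the following hold for $W=\Hom(\rho^c,\rho)\otimes L$.
\begin{enumerate}
\item The commutator subgroup of $\cG_K$ is Zariski dense in $\SL_2\times\SL_2$ under $(\rho,\rho^c)$.
\item $\dim H^1_f(\cG_K,\ad^0\rho\otimes L)=2g-1$.
\item $\dim H^1_f(\cG_K,W)\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $Q$ with $\Ob(\Ind\ad^0\rb)=0$. At an auxiliary prime a lift is a sum of characters, and its deformations are unobstructed since $q_N\to1$. Hence the map from lifts of $\rb$ with determinant $\eps$, framed above $\Sigma$, to local lifts above $\Sigma$ is formally smooth. This persists when $Q$ grows. In particular there is a lift $\rho_0$ with the prescribed local restrictions.

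Every such lift satisfies (1). Indeed, no proper algebraic subgroup of $\SL_2$ has $\SL_2(\F_p)$ as a subquotient, and $\ad^0\rho\not\cong\ad^0\rho^c$ because their Hodge--Tate weights differ.

Every such lift also satisfies (2). The local cohomology at $Q$ of a lattice is torsion free, so the vanishing of $\Ob$ modulo $\varpi$ kills the dual Selmer group. In the Greenberg--Wiles formula the places above $Q$ contribute $2g$, those above $p$ contribute $2$, and the complex place contributes $-3$.

It remains to arrange (3). For $\rho_0$, the representation $W=\rho_0\otimes\rho_0^c(-1)$ has two extensions $W^\pm$ to $\cG$, in which complex conjugation has invariants of dimension $1$ and $3$ respectively. Their weights are $\pm\nu,\pm(\nu+1)$, and they have no local cohomology at $Q$. Put
\[
\Ob_f^\pm=\operatorname{coker}\Bigl(\bigoplus_{v\in\Sigma}H^1_f(G_v,W^\pm)\to H^2_\Sigma(W^\pm)\Bigr),
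\]
which is dual to the dual Selmer group. The Greenberg--Wiles formula gives
\begin{equation}\label{euler}
\dim H^1_f(W^\pm)-\dim\Ob_f^\pm=\pm1 .
\end{equation}

Let $\fg=\Ind\ad^0\rho_0\otimes L$, which acts on $W^\pm$. Let $\phi_1,\dots,\phi_h$ be the union of bases of $H^1_f(W^+)$ and $H^1_f(W^-)$, with $\phi_i$ valued in $W_i$. The maps $X\mapsto X\phi_i$ define an extension
\[
0\to\bigoplus_iW_i\to M\to\fg\to0 .
\]
Every non-zero $\cG_K$-submodule of $M^*$ meets $\fg^*$. Otherwise a non-trivial combination of the $\phi_i$ would vanish in $H^1(\cG_K,\Hom(\fg,W))$. This is impossible, because $W\to\Hom(\fg,W)$ is a split injection. So Lemma \ref{TW} applies, and we enlarge $Q$ until $\Ob(M)=0$. This does not change the cohomology of $W^\pm$.

The image of $\bigoplus H^2_\Sigma(W_i)$ in $H^2_\Sigma(M)$ lies in $\Ob(M)$. Hence
\[
H^1_\Sigma(\fg)\to\bigoplus_iH^2_\Sigma(W_i),\qquad\kappa\mapsto(\kappa\cup\phi_i)_i,
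\]
is surjective. Choose $\kappa$ for which both maps $\kappa\cup{}:H^1_f(W^\pm)\to\Ob_f^\pm$ have maximal rank. By \eqref{euler}, their kernels have total dimension $1$.

After scaling, $\kappa$ is a first order deformation of $\rho_0$, trivialised above $\Sigma$. The two kernels consist of the Selmer classes that lift along it. By formal smoothness $\kappa$ extends to a family $\rho_s$ over $\OO[[s]]$ with constant local restrictions above $\Sigma$.

A cocycle is determined by its values on generators of $\cG_K$. So the Selmer cocycles for $\rho_s$ form the kernel of a matrix over $\OO[[s]]$. Its kernel over $L[[s]]$ is saturated, and reduces at $s=0$ to cocycles that lift to first order. It therefore has rank at most $4+1$, where $4$ is the dimension of the coboundaries. All but finitely many specialisations $s\in\varpi\OO$ then satisfy (3).
\end{proof}

Fix $Q$ and $\rho$. At each $q\in Q$ choose a place above $q$. Order the eigenvalues of $\overline r(\Frob_q)$ as $(\beta_1,\beta_2,\beta_2^{-1},\beta_1^{-1})$, with $\beta_1$ from $\rb$ and $\beta_2$ from $\rb^c$. For a symplectic deformation of $\overline r$, the inertial characters on the first two eigenlines make the coefficient ring an algebra over $S=\OO[[\Z_p^{2g}]]$.

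\begin{proposition}\label{family}
There are a local domain $\mathcal A\supset S$, finite over $S$, a deformation $r_{\mathcal A}:\cG\to\GSp_4(\mathcal A)$ of $\overline r$ with multiplier $\eps$, and $\OO$-points $x,y$ of $\mathcal A$ with the following properties.
\begin{enumerate}
\item At each $v\in\Sigma$, $r_{\mathcal A}$ factors through one irreducible component of the lifting ring, taken crystalline if $v=p$.
\item $r_x=\Ind\rho$.
\item $r_y$ is unramified at $Q$, so is a representation of $G_\Q$. It is automorphic, and its restriction to $G_{K(\zeta_{p^\infty})}$ is absolutely irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
At each $v\in\Sigma$ choose a component through $\Ind\rho$. Let $R$ be the universal ring for deformations to $\cG$ lying on these components. Consider the usual presentations of global rings over local ones for the groups $\cG_N$ \cite[\S4.2]{BG}. They have a bounded number of generators and relations, so they pass to the limit. The representation $\overline r$ is odd, the weights are regular, and the local ring at an auxiliary prime becomes smooth with two extra parameters. Hence every component of $R$ has dimension at least $2g+1=\dim S$.

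Let $R_0$ be the quotient of $R$ by the augmentation ideal of $S$. It is the corresponding deformation ring for $G_{\Q,\Sigma}$. Let $F'$ be the compositum of $F^+$ with a sufficiently general quadratic imaginary field in which $\Sigma$ splits. Then $\zeta_p\notin F'$, $\overline r$ is absolutely irreducible over $F'(\zeta_p)$, and $p\ge2(4+1)$.

By Proposition \ref{ordinary} and \cite[Theorem 4.4.1]{BLGGT}, $\overline r|_{G_{F'}}$ has an automorphic lift on the local components that contain the restrictions of $\Ind\rho$. These components are unique, and potentially diagonalisable above $p$. The corresponding polarised deformation ring is finite over $\OO$ by \cite[Theorem 10.1]{Th12}. The ring $R_0$ is finite over it, as in \cite[Lemma 1.2.3]{BLGGT}. Thus $R$ is finite over $S$.

Let $\mathcal A$ be a component of $R$ through $x$. It contains $S$ for reasons of dimension, so it has a point $y$ above the augmentation. The representation $r_y$ is regular and potentially diagonalisable. It is automorphic by \cite[Theorem 4.2.1]{BLGGT} and solvable descent.

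Suppose that $r_y$ is reducible over $K(\zeta_{p^\infty})$. Its two pieces are residually distinct, so each is stable under $G_K$. Then $r_y=\Ind\rho'$, where $\rho'$ lifts $\rb$. As $\rb\not\cong\rb^c$, the pieces are orthogonal and $\det\rho'=\eps$. The automorphic representation is then induced from a regular algebraic cuspidal representation of $\GL_2$ over $K$ with trivial central character. By Clozel's purity lemma the latter has the same weights at both embeddings. This contradicts the regularity of $r_y$.
\end{proof}

\section{The Shimura variety of $\mathrm U(2,2)$}

Let $\bG=\{g\in\GL_4(K):{}^t\overline gJg=J\}$, where $J$ is the antidiagonal symplectic matrix. Its locally symmetric spaces are unions of components of the four-dimensional Shimura variety of the similitude group \cite[\S2.1]{CS}. So $G_{K^{\rm ab}}$ acts on their cohomology, commuting with the Hecke operators and preserving the cup product. The involution $\theta(g)=\overline g$ is an automorphism of the Shimura datum. It therefore commutes with the Galois action.

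Take the level $\bG(\Z_v)$ at primes unramified in $K$, and a $\theta$-stable special parahoric subgroup at the ramified prime. The factors at $2$ and $\ell$ have pro-order prime to $p$. We may therefore pass to a neat normal subgroup and take invariants.

Our coefficient system $\cV$ is the tensor product of $\theta$-stable lattices in three representations:
\begin{itemize}
\item at $p$, the algebraic representation of highest weight $(\nu-1,0,0,1-\nu)$;
\item at $2$, the Steinberg representation of the finite reductive quotient;
\item at $\ell$, the irreducible representation of $\GL_4(\F_\ell)$ induced from $(\eta\circ\det)\boxtimes1$ on $\GL_2\times\GL_2$, where $\eta$ is the quadratic character.
\end{itemize}
All three are self-dual and $\theta$-invariant. So $\theta$ acts on cohomology as an involution and preserves the cup product up to sign. Write $X$ for the space of this level.

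We normalise Galois representations so that $\rt^{\,c}\cong\rt^{\,\vee}\otimes\eps$. Let $\fm$ be the maximal ideal attached to $\rb\oplus\rb^c$ in the Hecke algebra at split unramified primes. It is $\theta$-stable. The following facts hold at any level that is hyperspecial at $p$.

\smallskip
(F1) Each eigensystem $\Pi$ in the interior cohomology $H^4_![1/p]_\fm$ has a Galois representation $\rt_\Pi$ of $G_K$. It satisfies local-global compatibility and is crystalline with weights $\{-\nu,0,1,\nu+1\}$. Indeed, the base change of $\Pi$ \cite{Mok15} is cuspidal, because $\rb$ is not conjugate self-dual and $\rb^c\not\cong\rb\otimes\overline\eps^{\pm1}$. So \cite[Theorem 2.1.1]{BLGGT} and its complements apply. The involution $\theta$ replaces $\rt_\Pi$ by $\rt_\Pi^{\,c}$.

(F2) With torsion coefficients, $(H^i_c)_\fm=0$ for $i>4$. This is \cite[Theorem 1.3]{Kos}, extending \cite{CS}. It requires a split prime $q$ at which no ratio of two Frobenius eigenvalues equals $q$, and $\sigma_0$ provides one.

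(F3) There are a finite abelian extension $K'/K$, depending on the level, and an integer $j$ such that on the $\Pi$-eigenspace each $\sigma\in G_{K'}$ is killed by the characteristic polynomial of $(\wedge^2\rt_\Pi\otimes\eps^j)(\sigma)$. For Frobenius elements at split primes this is the congruence relation of Wedhorn \cite{Wed}, up to characters of finite order. One uses \cite{LS} to pass from the special to the generic fibre. We choose $K'$ to kill those characters and apply Chebotarev's theorem.

\begin{lemma}\label{fibre}
The eigensystem of $r_y|_{G_K}$ does not occur in the boundary cohomology of $X$ in characteristic zero. Its generalised eigenspace $H[y]$ in $H^4_c(X,\cV)[1/p]$ has dimension $6$. On $H[y]$, the involution $\theta$ is not a scalar and $G_{K^{\rm ab}}$ does not act unipotently.
\end{lemma}

\begin{proof}
Boundary eigensystems have reducible Galois representations, which proves the first claim. The base change to $K$ of the automorphic representation of $r_y$ is a stable tempered parameter for $\bG$. By \cite[Theorem 2.5.2]{Mok15}, each member of its packet occurs exactly once, and these account for $H[y]$.

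We claim that at each finite place the packet contains our type exactly once. This is clear outside $\Sigma$ and at $p$. Elsewhere we use Proposition \ref{family}(1).
\begin{itemize}
\item At the odd ramified prime, if there is one, $r_y|_{G_K}$ is unramified and symplectic. The packet consists of the constituents of an unramified principal series, which has one spherical line.
\item At $\ell$ the representation is a principal series with inertial characters $(\eta,\eta,1,1)$. It contains our type once.
\item Above $2$, inertia is unipotent and the monodromy has square zero. It has rank $2$, as it does modulo $\varpi$. The parameter is thus $\mathrm{St}\,\mu_1\oplus\mathrm{St}\,\mu_2$, with $\mu_i$ unramified and residually trivial. The determinant forces $\mu_1\mu_2=1$. The packet consists of the constituents of the representation induced from $\mathrm{St}\,\mu_1$ on the Siegel parabolic. This contains the finite Steinberg representation once.
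\end{itemize}

At infinity there are six discrete series, each contributing a line. They are indexed by the partitions of the infinitesimal character $\{\pm A,\pm B\}$ into an ordered pair of two-element subsets. The involution $\theta$ exchanges the two subsets and changes all signs. It therefore exchanges the lines indexed by $(\{\pm A\},\{\pm B\})$ and $(\{\pm B\},\{\pm A\})$, and is not a scalar.

The six lines have five different Hodge types, so $H[y]$ has five different Hodge--Tate weights. If $G_{K^{\rm ab}}$ acted unipotently, then its constituents as a $G_{K'}$-module would include five characters with different weights. For a dense set of $\sigma\in G_{K'}$ their values are distinct. By (F3), these values and the determinant then determine the characteristic polynomial of $\wedge^2r_y(\sigma)$. So $G_{K^{\rm ab}}$ would act unipotently on $\wedge^2r_y$. This is false already on $\rb\otimes\rb^c$.
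\end{proof}

\section{Patching}

Let $\Delta_N=\prod_{q\in Q_N}\F_q^\times(p)^2$ and $S_N=\OO[\Delta_N]$, a quotient of $S$. At $q\in Q_N$ we have $\bG(\Q_q)=\GL_4(\Q_q)$. Replace the level there by the subgroup of the Iwahori on which $t_1/t_4$ and $t_2/t_3$ have order prime to $p$, where the $t_i$ are the diagonal entries modulo $q$. Call the resulting space $X_N$.

Let $\fm_N$ be generated by $\fm$ and by the ideal of $U_q$-operators attached to the ordering $(\beta_1,\beta_2,\beta_2^{-1},\beta_1^{-1})$. Both $X_N$ and $\fm_N$ are $\theta$-stable. Put $H_N=H^4_c(X_N,\cV)_{\fm_N}$. By (F2), its formation commutes with base change over $S_N$. By \cite[Lemmas 6.5.8 and 6.5.9]{ACC}, its $\Delta_N$-coinvariants are $H^4_c(X,\cV)_\fm$.

Let $T_0$ be the product over $Q_N$ of the Hecke operators of the longest Weyl element. It is invertible, commutes with $\theta$ and inverts $\Delta_N$. It conjugates the transpose of each $U_q$-operator to the image of that operator under $\theta$. Hence
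\[
\langle u,v\rangle=\sum_{\delta\in\Delta_N}(u\cup T_0\delta^{-1}v)\,\delta
\]
is an $S_N$-bilinear form on $H_N$. The adjoint of a spherical Hecke operator $T$ is $\theta(T)$. The form factors through the image $M_N$ of $H_N$ in $H^4[1/p]$. Let $\T_N$ be the $S_N$-algebra generated by the split unramified Hecke operators acting on $M_N$. It is reduced.

The usual limits over $\mathcal F$ give finite $S$-modules $H\twoheadrightarrow M$ with a bilinear form and an involution $\theta$. They also give a complete Noetherian local $S$-algebra $\T$ acting on $M$. The abstract group $\cG'=\prod_NG_{K^{\rm ab}}$ acts on $M$, commutes with $\T$ and $\theta$, and preserves the form. It maps to $\cG_K$, with image containing all commutators.

By (F1), $\T$ carries a conjugate self-dual pseudorepresentation $\Tr\rt$ of $\cG_K$, whose values generate it topologically. At $q\in Q$ this is a sum of four characters, whose restrictions to inertia have the form $(\xi_1,\xi_2,\xi_2^{-1},\xi_1^{-1})$ and are given by $S$. By (F3), each $\sigma\in\cG'$ is killed on $M$ by the characteristic polynomial $P_\sigma\in\T[X]$ of $\wedge^2\rt(\sigma)$.

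Since $\rb\not\cong\rb^c$, \cite[Theorem 1.4.4]{BC} describes the image of $\T_N[G_K]$ in $\prod_\Pi\operatorname{End}\rt_\Pi$. It is a generalised matrix algebra $D_N$, with $2\times2$ blocks whose entries lie in $\T_N$ on the diagonal and in modules $B_N,C_N\subset\T_N[1/p]$ off the diagonal. These modules have a bounded number of generators. Let $D,B,C$ be the limits, so that $BC\subset\T$ is the ideal of reducibility.

\begin{lemma}\label{lgc}
Every finite-dimensional continuous $D[1/p]$-module is crystalline above $p$. The spherical Hecke operators at $p$ act on $M[1/p]$ through elements of $\T[1/p]$. At a point of $\T$ with pseudorepresentation $\Tr\rho+\Tr\rho^c$, their values are those given by the Frobenius eigenvalues of $\rho\oplus\rho^c$.
\end{lemma}

\begin{proof}
Each $D_N$ is a lattice in a crystalline representation with weights in $[-\nu,\nu+1]$. The first claim follows from Liu's theorem that a limit of torsion crystalline representations with bounded weights is crystalline \cite{Liu}.

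Let $R_N$ be the completion of $\T_N[B_Nu,C_Nu^{-1}]\subset\T_N[1/p][u^{\pm1}]$ at its graded maximal ideal. It is reduced and flat over $\OO$, and it carries a lift of $\rb\oplus\rb^c$. Each of its $\overline\Q_p$-points gives some $\rt_\Pi$. So it receives a map from the crystalline lifting ring at $p$.

After inverting $p$, the latter ring contains the coefficients of the characteristic polynomial of Frobenius \cite{Kis}. Hence for each spherical operator $T$ there are an integer $e$ and an element of the lifting ring, both independent of $N$, such that this element maps to $p^eT$. The grading shows that $p^eT\in\T_N$. Now apply the homomorphism $R_N\to\T_N/B_NC_N$ that kills the non-zero degrees, and pass to the limit.
\end{proof}

An $\OO$-point $s$ of $S$ gives characters $\xi_N$ of $\Delta_N$ modulo any $\varpi^j$, for $\mathcal F$-almost all $N$. Let $X_N^0$ be the space of Iwahori level at $Q_N$, and put
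\[
\mathbf H^i(s)=\Bigl(\varprojlim_j\prod\nolimits_{\mathcal F}H^i(X_N^0,\cV/\varpi^j\otimes\xi_N)_{\fm_N}\Bigr)[1/p].
\]
Define $\mathbf H^i_c(s)$ and the boundary cohomology $\mathbf H^i_\partial(s)$ similarly. These spaces have finite dimension. The fibre of $H$ at $s$ is $\mathbf H^4_c(s)$. Poincar\'e duality and $T_0$ identify its dual with $\mathbf H^4(s)$, and the form with the natural map $\mathbf H^4_c(s)\to\mathbf H^4(s)$. Below, a hat denotes completion after inverting $p$.

\begin{lemma}\label{perfect}
Suppose that a $\theta$-stable eigensystem $\mathbf e$ above $s$, including the operators at $p$, does not occur in $\mathbf H^*_\partial(s)$. Then $\widehat H_{\mathbf e}=\widehat M_{\mathbf e}$ is free over $\widehat S_s$, and the form on it is perfect.
\end{lemma}

\begin{proof}
The module $\widehat H_{\mathbf e}$ is an orthogonal summand of $H\otimes\widehat S_s$, and the form on its fibre is non-degenerate. So the Gram matrix of a minimal set of generators is invertible. These generators are then a basis, and the map to $M$ is injective.
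\end{proof}

\begin{proposition}\label{aty}
We have $\widehat\T_y=\widehat S_y$, and $\widehat M_y$ is free of rank $6$ over this ring. There is a homomorphism $\T\to\mathcal A$ taking $\Tr\rt$ to $\Tr r_{\mathcal A}|_{\cG_K}$.
\end{proposition}

\begin{proof}
Above the augmentation, the spaces $\mathbf H$ are the cohomology groups of $X$. So $\widehat M_y$ is free of rank $6$ over $\widehat S_y$ by Lemmas \ref{fibre} and \ref{perfect}.

The main theorem of \cite{Th22} says that the adjoint Bloch--Kato Selmer group of a regular algebraic polarised cuspidal representation vanishes if its Galois representation is irreducible over $K(\zeta_{p^\infty})$. It applies to $r_y|_{G_K}$ by Proposition \ref{family}(3). At places not above $p$ the Bloch--Kato condition is empty, by genericity.

Therefore a crystalline conjugate self-dual deformation of $r_y|_{\cG_K}$ over an Artinian $L$-algebra is determined by its inertial characters at $Q$. By Lemma \ref{lgc}, $\widehat S_y\to\widehat\T_y$ is surjective. It is injective because $\widehat M_y$ is free. For the same reason, the pushforward of $\rt$ along $\widehat S_y\to\widehat{\mathcal A}_y$ is $r_{\mathcal A}|_{\cG_K}$. Now $\T$ is a quotient of the universal pseudodeformation ring, and the domain $\mathcal A$ embeds in $\widehat{\mathcal A}_y$. So the map from that ring to $\mathcal A$ factors through $\T$.
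\end{proof}

We may thus regard $x$ as a point of $\T$. Put $\Lambda=\widehat\T_x$, with maximal ideal $\fm_x$.

\begin{proposition}\label{atx}
The ring $\Lambda$ is regular of dimension $2g$, and $\theta$ acts trivially on it. The pseudorepresentation over $\Lambda$ comes from a representation
\[
\rt=\begin{pmatrix}\rho_{11}&\rho_{12}\\ t\rho_{21}&\rho_{22}\end{pmatrix},\qquad t\in\fm_x\setminus\fm_x^2 .
\]
Modulo $\fm_x$, the diagonal blocks are $\rho$ and $\rho^c$, and $\rho_{12},\rho_{21}$ define non-split extensions between them.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.5.5]{BC}, the duals of the fibres of $B$ and $C$ at $x$ embed in $H^1(\cG_K,W)$ and $H^1(\cG_K,W^*)$. Their images are crystalline by Lemma \ref{lgc}. As $W^*\cong W$, Proposition \ref{point}(3) shows that $B\otimes\Lambda$ and $C\otimes\Lambda$ are cyclic. Write $BC\Lambda=t\Lambda$.

Over $\Lambda/t$ the pseudorepresentation is the sum of a deformation $\rho_1$ of $\rho$ and of $\rho_1^{c\vee}\otimes\eps$. So the tangent space of $\Lambda/t$ embeds in $H^1_f(\cG_K,\ad\rho\otimes L)$. The determinant of $\rho_1$ is unramified at $Q$ and crystalline, so it is constant by class field theory. By Proposition \ref{point}(2), this tangent space has dimension at most $2g-1$.

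On the other hand, the image of $\T$ in $\mathcal A$ is a domain, finite over $S$ and containing it. Hence $\dim\Lambda\ge2g$. It follows that $\Lambda$ is regular, that $t\notin\fm_x^2$, and that $\Lambda$ is the completion of that image. As $r_{\mathcal A}$ is a representation of $\cG$, the action of $\theta$ is trivial. Since $t\ne0$, the modules $B\otimes\Lambda$ and $C\otimes\Lambda$ are free, and a choice of bases gives $\rt$.
\end{proof}

\section{Applying duality}

We first show that the boundary is absent at $x$. This is where Section 2 is used.

\begin{proposition}\label{boundary}
The eigensystem at $p$ given by the Frobenius eigenvalues of $\rho\oplus\rho^c$ does not occur in $\mathbf H^*_\partial(x)$.
\end{proposition}

\begin{proof}
Only the Siegel stratum survives localisation at $\fm$, because the other strata give Galois representations containing a character \cite[Theorem 2.4.2]{ACC}. It is a union of torus bundles over Bianchi orbifolds, and we use its Leray spectral sequence.

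The Hecke operators of $\bG$ act through the Satake map. We normalise that map so that a Bianchi eigensystem with representation $\rho'$ gives $\rho'\oplus\rho'^{\,c\vee}\otimes\eps$. The Bianchi maximal ideals that occur then have representation $\rb$ or $\rb^c$. The Bernstein centres at $Q_N$ also act through those of the Levi subgroup, so these ideals are good.

At $2$, the coefficients on the base are summands of those of Iwahori level. At $\ell$, the Jacquet module of our type has three constituents. Two are quadratic characters of the determinant. The third has central character ramified at $\mathfrak l$, and is excluded because $\det\rb=\overline\eps$. So the levels and characters are as in Section 2.

At $p$, Kostant's theorem describes the cohomology of the fibres, up to torsion bounded independently of $N$ and $j$. Its pieces are indexed by the two-element subsets $I$ of $\{-\nu,0,1,\nu+1\}$. The piece for $I$ is the Bianchi weight with Hodge--Tate weights $I$ at $\tau_0$ and $\{1-i:i\notin I\}$ at $\tau_1$. At both embeddings the weights sum to $1+d$, where $d\in\{0,\pm\nu,\pm(\nu+1)\}$. If $d=0$, the piece is $V_\nu$ through one of the two embeddings. Comparing central characters with $\det\rb=\overline\eps$ gives $(p-1)\mid d$.

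Suppose our eigensystem occurs in the limit of the cohomology of one of these pieces. At each prime above $p$, the two Bianchi Satake parameters $u_1,u_2$ are then among the four Frobenius eigenvalues of $\rho\oplus\rho^c$. For $V_\nu$, the operators of Lemma \ref{slope} have eigenvalues
\[
T=p^\nu(u_1+u_2),\qquad Z=u_1u_2/N\fp ,
\]
and $Z$ is a unit. An operator that kills cohomology modulo $p$ is divisible by $p$ on the limit of the integral cohomology. So its eigenvalues have valuation at least $1$.

If $p$ splits, then $d=0$ and $\val(T^2-Z)\ge1$. Hence $T$ is a unit, and $u_1,u_2$ have valuations $-\nu$ and $\nu+1$. The eigenvalues of $\rho_{\fp_0}$ have valuations in $[0,1]$, so $\{u_1,u_2\}=\{p^{-\nu}\alpha,p^{\nu+1}/\alpha\}$. Then $Z=1$ and $\val(\alpha^2-1)\ge1$, contrary to Proposition \ref{local}.

If $p$ is inert, then $d\in\{0,\pm\nu\}$, and the central character gives $\val(u_1u_2)=2+2d$. Each $u_i$ is $p^{-\nu}\alpha$ or $p^{\nu+2}/\alpha$, with $0\le\val\alpha<1$. This forces $d=0$ and $u_1\ne u_2$. Then $Z=1$ and $T\equiv\alpha\pmod p$. So $\val(\alpha(\alpha^2-1))\ge1$, again contrary to Proposition \ref{local}.
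\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\mathcal M=\widehat M_x$ and $\overline{\mathcal M}=\mathcal M/\fm_x\mathcal M$. By Lemma \ref{lgc}, Lemma \ref{perfect} and Proposition \ref{boundary}, $\mathcal M$ is free over $\widehat S_x$ with a perfect form. It has depth $2g$, so it is free over the regular ring $\Lambda$.

The points $x$ and $y$ lie on one component of $\T$, on which $\theta$ acts trivially. By Proposition \ref{aty} and Lemma \ref{fibre}, $\mathcal M$ has rank $6$, both eigenspaces $\mathcal M^\pm$ of $\theta$ are non-zero, and $\cG'$ does not act unipotently on $\mathcal M$.

The ring $\Lambda$ acts by self-adjoint operators, and $\Hom_{\widehat S_x}(\Lambda,\widehat S_x)\cong\Lambda$. So the form lifts to a perfect $\Lambda$-bilinear form. It is invariant under $\cG'$, and invariant up to sign under $\theta$.

(i) \emph{The character of $\mathcal M$.} Since $r_{\mathcal A}$ is symplectic, $P_\sigma=(X-1)^2P'_\sigma$ for $\sigma\in\cG'$. Here $P_\sigma'$ reduces to the characteristic polynomial of $\sigma$ on $W$. Call $\sigma$ \emph{regular} if its eigenvalues on $W$ are distinct and different from $1$.

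A polynomial identity in the matrix entries of $\sigma$ that holds for regular $\sigma$ holds for all $\sigma$. To see this, take the Zariski closure of $\cG'$ in the representations concerned, including $\rho\oplus\rho^c$. By Proposition \ref{point}(1), each of its components maps onto $\SL_2\times\SL_2$.

Take this closure for $\overline{\mathcal M}\oplus\rho\oplus\rho^c$. The relation $P_\sigma(\sigma)=0$ shows that the kernel of its map to $\SL_2\times\SL_2$ is unipotent. It also shows that the weights of the constituents of $\overline{\mathcal M}$ are $0$ or $(\pm1,\pm1)$. So these constituents are $W$ or trivial.

If all were trivial, then $P'_\sigma(\sigma)$ would be invertible for regular $\sigma$. We would get $(\sigma-1)^2=0$ on $\mathcal M$ for all $\sigma$, which we have excluded. So the constituents are $W,1,1$. For regular $\sigma$, Hensel's lemma now shows that the characteristic polynomial on $\mathcal M$ is $P_\sigma$. Hence
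\begin{equation}\label{trace}
\Tr(\sigma\mid\mathcal M)=\Tr\wedge^2\rt(\sigma)\qquad\text{for all }\sigma\in\cG'.
\end{equation}

(ii) \emph{The splitting.} As $W$ is self-dual and occurs once, $\overline{\mathcal M}{}^+$ and $\overline{\mathcal M}{}^-$ are not dual to each other. So each is self-dual. The one containing $W$ has dimension $4$ or $5$, so $W$ is a submodule or a quotient of it. By self-duality $W$ is both, and is therefore a direct summand of $\overline{\mathcal M}$.

Fix a regular $\sigma_1$. Let $e\in\Lambda[\cG']$ be a polynomial in $\sigma_1$ that is congruent to $1$ modulo $P'_{\sigma_1}$ and to $0$ modulo $(X-1)^2$. It acts on $\mathcal M$ as an idempotent, and on $\overline{\mathcal M}$ as the projection to $W$, which commutes with $\cG'$. Thus $e\sigma(1-e)$ and $(1-e)\sigma^{-1}e$ both vanish modulo $\fm_x$, and
\begin{equation}\label{square}
\Tr\bigl(e\sigma(1-e)\sigma^{-1}\mid\mathcal M\bigr)\in\fm_x^2\qquad\text{for all }\sigma\in\cG'.
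\end{equation}

(iii) \emph{The same trace on the Galois side.} Conjugating within matrices of the shape in Proposition \ref{atx}, we may assume that $\rt(\sigma_1)$ is block diagonal. Then $1-e$ projects $\wedge^2\rt$ onto the determinants of the two diagonal blocks. Since $\det\rt(\sigma)=1$, Jacobi's formula for the minors of an inverse gives
\begin{align*}
\Tr\bigl(e\sigma(1-e)\sigma^{-1}\mid\wedge^2\rt\bigr)&=2\bigl(1-\det\rho_{11}\det\rho_{22}-t^2\det\rho_{12}\det\rho_{21}\bigr)\\
&\equiv-2t\Tr\bigl(\rho_{11}^{-1}\rho_{12}\rho_{22}^{-1}\rho_{21}\bigr)\pmod{t^2},
\end{align*}
where the blocks are evaluated at $\sigma$.

Let $\mathcal N\subset\cG_K$ be the image of the subgroup of $\cG'$ on which $\rho$ and $\rho^c$ are trivial. As $t\notin\fm_x^2$, equations \eqref{trace} and \eqref{square} show that
\begin{equation}\label{isotropic}
\Tr\bigl(\rho_{12}(\sigma)\rho_{21}(\sigma)\bigr)\equiv0\pmod{\fm_x}\qquad\text{for all }\sigma\in\mathcal N .
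\end{equation}

Modulo $\fm_x$, the pair $(\rho_{12},\rho_{21})$ restricts to a $\cG_K$-equivariant homomorphism $\mathcal N\to W\oplus W^*$. The inertia element $\gamma$ at $\mathfrak l$ is central in $\cG_K/\mathcal N$ and acts on $W$ as $-1$. So $H^1(\cG_K/\mathcal N,W)=0$. Both extensions in Proposition \ref{atx} are non-split, so both components of this homomorphism are non-zero.

The span of its image is therefore either $W\oplus W^*$ or the graph of an isomorphism $W\to W^*$. Such an isomorphism is symmetric, because $W$ is absolutely irreducible and orthogonal. In neither case does the quadratic form $(w,w^*)\mapsto w^*(w)$ vanish on the span. But a quadratic form that vanishes on an additive subgroup vanishes on its span, so this contradicts \eqref{isotropic}. Hence \eqref{fermat} has no non-trivial solution for $p\ge11$. With \cite{GR}, this proves the theorem.
\end{proof}

\begin{thebibliography}{99}
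\bibitem{Ai} A. Aigner, \emph{\"Uber die M\"oglichkeit von $x^4+y^4=z^4$ in quadratischen K\"orpern}, Jahresber. DMV 43 (1934); \emph{Die Unm\"oglichkeit von $x^6+y^6=z^6$ und $x^9+y^9=z^9$ in quadratischen K\"orpern}, Monatsh. Math. 61 (1957).
\bibitem{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem{AKT} P. Allen, C. Khare, J. Thorne, \emph{Modularity of $\GL_2(\F_p)$-representations over CM fields}, Camb. J. Math. 11 (2023).
\bibitem{AN} P. Allen, J. Newton, \emph{Monodromy for some rank two Galois representations over CM fields}, Doc. Math. 25 (2020).
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{AS} A. Ash, G. Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. 53 (1986).
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
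\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{BG} R. Bellovin, T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).
\bibitem{CN} A. Caraiani, J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Ell} J. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. 162 (2001).
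\bibitem{FS} N. Freitas, S. Siksek, \emph{Fermat's Last Theorem over some small real quadratic fields}, Algebra Number Theory 9 (2015).
\bibitem{GR} B. Gross, D. Rohrlich, \emph{Some results on the Mordell--Weil group of the Jacobian of the Fermat curve}, Invent. Math. 44 (1978).
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{HST} M. Harris, D. Soudry, R. Taylor, \emph{$l$-adic representations associated to modular forms over imaginary quadratic fields I}, Invent. Math. 112 (1993).
\bibitem{Hel} E. Hellmann, \emph{Families of $p$-adic Galois representations and $(\varphi,\Gamma)$-modules}, Comment. Math. Helv. 91 (2016).
\bibitem{JM} F. Jarvis, P. Meekin, \emph{The Fermat equation over $\Q(\sqrt2)$}, J. Number Theory 109 (2004).
\bibitem{Kam} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992).
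\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{KM} M. Kenku, F. Momose, \emph{Torsion points on elliptic curves defined over quadratic fields}, Nagoya Math. J. 109 (1988).
\bibitem{Kis} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.
\bibitem{LS} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).
\bibitem{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem{Man} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem{Mok14} C. P. Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).
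\bibitem{Mok15} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015).
\bibitem{MT} C. P. Mok, F. Tan, \emph{Overconvergent families of Siegel--Hilbert modular forms}, Canad. J. Math. 67 (2015); arXiv:1208.1093.
\bibitem{Mor} L. J. Mordell, \emph{The Diophantine equation $x^4+y^4=1$ in algebraic number fields}, Acta Arith. 14 (1968).
\bibitem{OAI} OpenAI, \emph{Modularity of elliptic curves over imaginary quadratic fields}, preprint, October 2026, \url{github.com/openai/math}.
\bibitem{Rib} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. 34 (1976).
\bibitem{RS} B. Roberts, R. Schmidt, \emph{Local newforms for $\GSp(4)$}, Lecture Notes in Math. 1918, 2007.
\bibitem{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{Sch18} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
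\bibitem{SS} M. H. \c Seng\"un, S. Siksek, \emph{On the asymptotic Fermat's Last Theorem over number fields}, Comment. Math. Helv. 93 (2018).
\bibitem{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem{Th12} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).
\bibitem{Th22} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
\bibitem{T1} G. \c Turca\c s, \emph{On Fermat's equation over some quadratic imaginary number fields}, arXiv:1710.10163.
\bibitem{T2} G. \c Turca\c s, \emph{On Serre's modularity conjecture and Fermat's equation over quadratic imaginary fields of class number one}, arXiv:1908.11690.
\bibitem{Var} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$}, Forum Math. Sigma 12 (2024).
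\bibitem{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. reine angew. Math. 524 (2000).
\end{thebibliography}

\end{document}
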